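\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\bu}{\mathbf u}
\newcommand{\ba}{\mathbf a}
\newcommand{\bv}{\mathbf v}
\newcommand{\bg}{\mathbf g}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Twisted horocycle integrals beyond the exponent $5/6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that twisted ergodic integrals of the horocycle flow grow at most like $T^{5/6-\delta}$, with $\delta=10^{-5}$, on every hyperbolic surface of finite area. In the non-compact case there is an additional factor, which depends on the height of a single point of the geodesic orbit. This improves the bound of Flaminio, Forni and Tanis by a power of $T$. As an application we lower Good's exponent for Fourier coefficients of cusp forms on arbitrary non-uniform lattices. We also show that every horocycle orbit on a compact surface equidistributes at the times $n^{1+\theta}$ for $0\le\theta<1/5$. The main new ingredient is cancellation among the close returns of a horocycle arc, which we derive from a bilinear estimate for exponential sums over arbitrary well-spaced sets.
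\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to show that the exponent $5/6$, obtained by Flaminio, Forni and Tanis \cite{FFT} for twisted ergodic integrals of horocycle flows, is not optimal for any hyperbolic surface of finite area. We deduce new bounds for Fourier coefficients of cusp forms and for ergodic sums of horocycle maps.

Let $\Gamma$ be a lattice in $G=\SL(2,\R)$ and let $M=\Gamma\backslash G$. Let $\{h_t\}$ and $\{a_t\}$ be the stable horocycle flow and the geodesic flow, and let $W^s(M)$ be the $L^2$ Sobolev space of order $s$. Denote by $d_M(x)$ the hyperbolic distance from the base point of $x$ to a fixed point of $\Gamma\backslash\mathbb H$. The \emph{height} of $x$ is $H(x):=e^{d_M(x)}$. Throughout the paper
\[
\delta:=10^{-5}.
\]

\begin{theorem}\label{thm:main}
There is a constant $C_\Gamma>0$ such that, for all $x\in M$, all $T\ge1$, all $\lambda\in\R$ with $|\lambda T|\ge1$ and all $f\in W^4(M)$,
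\[
\Big|\int_0^T e^{i\lambda t}f\circ h_t(x)\,dt\Big|\le C_\Gamma\|f\|_4\,H(a_{\log T}(x))^{1/2}\,\frac{T}{|\lambda T|^{1/6+\delta}}\,.
\]
\end{theorem}

The height is bounded when $M$ is compact. The factor $H(a_{\log T}(x))$ is also bounded when $x$ lies on a closed horocycle of length $T$. In these two cases, for fixed $\lambda\ne0$, the bound is $O(T^{5/6-\delta})$. The exponent does not depend on the spectral gap, and no arithmetic assumption is made.

A power saving over the trivial bound was obtained by Venkatesh \cite{V}, with an exponent depending on the spectral gap. Tanis and Vishe \cite{TV} reached the uniform exponent $8/9$. Theorem~1.1 of \cite{FFT} gives, in the two cases above,
\[
C_s\|f\|_s\,(1+|\lambda|^{-1/6})\,T^{5/6}\log^{1/2}|\lambda T|\qquad(s>7),
\]
and we know of no later improvement of the exponent. In the general non-compact case that theorem assumes a bound $d_M(a_y(\cdot))\le Ay+O(1)$, $y>0$, at both ends of the arc, and loses a factor $T^{2A/(1-A)}$. Under the same assumption at $x$ alone, Theorem~\ref{thm:main} loses $T^{A/2}$.

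Integrals over closed horocycles are Fourier coefficients, and we obtain the following.

\begin{corollary}\label{cor:cusp}
Let $\Gamma$ be any lattice containing $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. If $f=\sum_{n\ge1}b_ne^{2\pi inz}$ is a holomorphic cusp form of integral weight $k$ for $\Gamma$, then
\[
|b_n|\le C_f\,n^{k/2-1/6-\delta}.
\]
If $f=\sum_{n\ne0}b_n\sqrt y\,K_\nu(2\pi|n|y)e^{2\pi inx}$ is a Maass cusp form for $\Gamma$, then $|b_n|\le C_f|n|^{1/3-\delta}$.
\end{corollary}

For general lattices the previous exponents were $k/2-1/6$, due to Good \cite{Go}, and $1/3+\epsilon$, due to Bernstein and Reznikov \cite{BR}. Whether Good's bound can be improved is mentioned as an open question in the introduction of \cite{FFT}. For congruence lattices much stronger bounds are of course known.

For horocycle maps we have the following sharpening of the main estimate in \cite[Theorem~1.2]{FFT}.

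\begin{corollary}\label{cor:maps}
For all $x\in M$, $L>0$, integers $N\ge1$ with $NL\ge1$, and $f\in W^5(M)$,
\[
\Big|\sum_{n=0}^{N-1}f\circ h_{nL}(x)-\frac1L\int_0^{NL}f\circ h_t(x)\,dt\Big|\le C_\Gamma\|f\|_5\,H(a_{\log NL}(x))^{1/2}(NL)^{5/6-\delta}.
\]
\end{corollary}

Our last result concerns Shah's question on sparse equidistribution.

\begin{theorem}\label{thm:shah}
Let $M$ be compact and $0\le\theta<1/5$. For every $x\in M$ and $f\in C(M)$, the averages $N^{-1}\sum_{n<N}f\circ h_{n^{1+\theta}}(x)$ converge to the mean value of $f$.
\end{theorem}

Venkatesh \cite{V} proved this for small $\theta$, and the 2015 version of \cite{FFT} covers $\theta<1/13$ (the range is quoted as $\theta<1/12$ in \cite{An}). Theorem~\ref{thm:shah} does not rely on the gain $\delta$. It follows from an extension of the exponent $5/6$ to non-linear phases.

We do not obtain the optimal exponent in Theorem~\ref{thm:main}, which is expected to be $1/2+\epsilon$. By the proof of Corollary~\ref{cor:cusp}, that exponent would imply the Ramanujan--Petersson conjecture for Maass forms. The value of $\delta$ has not been optimized.

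\smallskip
We now describe the method. As in \cite{V}, we average $f$ along the flow, against the twist, over a time $K$. The averaged function is nearly constant at the transverse scales $K^{-1}$ and $K^{-2}$, so the horocycle arc can be thickened to a tube of volume $TK^{-3}$. It remains to control the self-intersections of the tube, that is, the close returns of the arc. Counting them and taking $K=T^{1/3}$ gives the exponent $5/6$. These scales, and the combination of a trace theorem with a count of returns, come from \cite{FFT}; see also \cite{RS} for a related thickening argument.

We keep the phases of the returns. As in the classical computation of the norm of a Poincar\'e series, they form a sum of Kloosterman sums for a conjugate of $\Gamma$. Any power saving in this sum allows a smaller $K$, and hence a better exponent. We turn the sum into a bilinear form by factoring the lattice elements, an idea used in other settings by Bourgain and Kontorovich \cite{BK} and by Bourgain and Dyatlov \cite{BD}. The phase oscillates too quickly for the large sieve to apply. As in Vinogradov's method \cite[\S8.5]{IK}, we therefore take a high power and group together the terms with nearby Taylor coefficients. Our points have no arithmetic structure, and in place of a mean value theorem we use a pigeonhole argument on scales. On a short interval many of the phases nearly coincide, while on a unit interval they are almost all distinct. At some intermediate scale they separate by an amount which is large enough to produce cancellation and small enough for the sum to be replaced by an integral.

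\section{Statement of results}

Let
\[
X=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad U=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad V=\begin{pmatrix}0&0\\1&0\end{pmatrix},
\]
and put $\bu(t)=\exp(tU)$, $\ba(y)=\exp(yX/2)$, $\bv(\zeta)=\exp(\zeta V)$. Then $h_t(x)=x\bu(t)$, $a_y(x)=x\ba(y)$, and
\begin{equation}\label{eq:comm}
\ba(y)\bu(t)\ba(-y)=\bu(e^yt),\qquad \ba(y)\bv(\zeta)\ba(-y)=\bv(e^{-y}\zeta).
\end{equation}
Implied constants may depend on $\Gamma$ and on fixed cut-off functions.

We write $\|f\|$ for the $L^2$ norm, and $\|f\|_s$ for the maximum of $\|Df\|$ over the words $D$ of length at most $s$ in $X,U,V$. The \emph{foliated norm} $|f|_*$ is the maximum of $\|Df\|$ over the words of length at most $3$ in $X,V$ which contain $V$ at most once. By \eqref{eq:comm}, for $\lambda>0$,
\begin{equation}\label{eq:rescale}
f\circ h_{t/\lambda}=(f\circ a_{\log\lambda})\circ h_t\circ a_{-\log\lambda},\qquad |f\circ a_{\log\lambda}|_*\le\max(1,\lambda)|f|_*.
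\end{equation}
By density and Sobolev embedding, we may assume that $f$ is smooth with all derivatives in $L^2$.

For $z=\Gamma g_0\in M$ let $\Lambda_z=g_0^{-1}\Gamma g_0$ be its stabilizer. The entries of $\gamma\in\Lambda_z$ are always denoted by $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, and $\|\gamma\|$ is the operator norm. The following lemma is all that we use about the lattice.

\begin{lemma}\label{lem:count}
For $z\in M$ and $r\ge1$,
\begin{equation}\label{eq:count}
\#\{\gamma\in\Lambda_z:\|\gamma\|\le r\}\ll H(z)\,r^2.
\end{equation}
If $z=a_{\log T}(x)$, $1\le T'\le T$ and $0\le t\le2T$, then
\begin{equation}\label{eq:height}
H(a_{\log T'}h_t(x))\ll(T/T')H(z).
\end{equation}
\end{lemma}

\begin{proof}
We have $\operatorname{dist}(i,gi)=2\log\|g\|$ in $\mathbb H$. The number of $\gamma\in\Lambda_z$ which move $i$ by at most $2$ is $O(H(z))$. Indeed, it is bounded on compact sets, and far enough in a cusp such elements are, up to sign, translations by integers $n\ll H(z)$. So the unit discs centered at the points $\gamma i$ overlap with multiplicity $O(H(z))$. Those with $\|\gamma\|\le r$ lie in a disc of area $O(r^2)$, which gives \eqref{eq:count}. For \eqref{eq:height}, use $H(zg)\le\|g\|^2H(z)$ and $a_{\log T'}h_t(x)=z\bu(t/T)\ba(\log(T'/T))$.
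\end{proof}

\subsection{Twisted horocycle flows}
Put $\eta:=10^{-4}$. Our key estimate saves the factor $N^{-\eta}$ over the bound given by \eqref{eq:count}.

\begin{theorem}\label{thm:kloos}
Let $N\ge1$ be an integer, $N^{2.9}\le T\le N^{3.001}$ and $\kappa\in[-3,3]$. Let $w_1,w_2,w_3$ be $1$-Lipschitz functions on $\R$, with $w_1,w_2$ supported in $[-1,1]$ and $w_3$ supported in $[1,4]$. Then, for every $z\in M$,
\[
\sum_{\gamma\in\Lambda_z,\ c>0}w_1\Big(\frac ac\Big)w_2\Big(\frac dc\Big)w_3\Big(\frac cN\Big)\,e^{iT(a+d-\kappa)/c}\ll H(z)N^{2-\eta}.
\]
\end{theorem}

From it we derive a weighted form of Theorem~\ref{thm:main}. Let $w(r):=\max(0,1-|2r-1|)$ be the tent function on $[0,1]$.

\begin{theorem}\label{thm:tent}
For all $x\in M$ and $T\ge1$,
\[
\int w(t/T)\,e^{it}f\circ h_t(x)\,dt\ll H(a_{\log T}(x))^{1/2}\,|f|_*\,T^{5/6-\delta}.
\]
\end{theorem}

Both theorems are proved in Section~\ref{sec:equi}. We also use the following bounds, proved in Section~\ref{sec:trace}. If $T\ge1$, $z=a_{\log T}(x)$ and $0\le t\le2T$, then
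\begin{equation}\label{eq:crude}
\int_t^{t+1}|f\circ h_r(x)|\,dr\ll(TH(z))^{1/2}|f|_*,\qquad|f\circ h_t(x)|\ll(TH(z))^{1/2}\|f\|_3.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By complex conjugation we may assume $\lambda>0$. Let $z=a_{\log T}(x)$, and suppose first that $\lambda=1$. Choose $n$ with $2^n\le T<2^{n+1}$. On $[0,1]$ we have
\[
1=w(r)+\frac12\sum_{j=1}^n\big[w(2^jr)+w(2^j(1-r))\big]+(1-2^{n+1}r)_++(1-2^{n+1}(1-r))_+.
\]
Insert this identity, with $r=t/T$, in the integral. By Theorem~\ref{thm:tent} and \eqref{eq:height}, a tent of length $2^{-j}T$ contributes $O\big((2^jH(z))^{1/2}(2^{-j}T)^{5/6-\delta}|f|_*\big)$, which is summable in $j$. The last two terms are bounded by \eqref{eq:crude}. The integral is therefore $O(H(z)^{1/2}T^{5/6-\delta}|f|_*)$.

The rescaling \eqref{eq:rescale} replaces $(x,T)$ by $(a_{-\log\lambda}(x),\lambda T)$ and leaves $z$ unchanged. Hence, whenever $\lambda T\ge1$,
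\begin{equation}\label{eq:lambda}
\int_0^Te^{i\lambda t}f\circ h_t(x)\,dt\ll\lambda^{-1}\max(1,\lambda)\,H(z)^{1/2}(\lambda T)^{5/6-\delta}|f|_*.
\end{equation}
This proves the theorem for $\lambda\le1$. For $\lambda>1$ we integrate by parts once, which gains a factor $\lambda^{-1}$. We then apply \eqref{eq:lambda} to $Uf$, and \eqref{eq:crude} to the boundary terms.
\end{proof}

\subsection{Fourier coefficients of cusp forms}

\begin{proof}[Proof of Corollary~\ref{cor:cusp}]
Lift $f$ to $M$ by $\tilde f(\Gamma g)=f(gi)(ci+d)^{-k}$, where $(c,d)$ is the bottom row of $g$ and $k=0$ for a Maass form. Since $f$ is cuspidal, $\tilde f\in W^4(M)$. For $x=\Gamma\ba(-\log T)$ the point $a_{\log T}(x)$ does not depend on $T$, and $\tilde f\circ h_t(x)=T^{-k/2}f((t+i)/T)$. By Theorem~\ref{thm:main}, for $T\ge1$ and $n\ne0$,
\[
\frac1T\int_0^Te^{-2\pi int/T}\tilde f\circ h_t(x)\,dt\ll_f|n|^{-1/6-\delta}.
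\]
In the holomorphic case take $T=n$; the left side is $e^{-2\pi}n^{-k/2}b_n$. In the Maass case fix $y_0\in(0,1]$ with $K_\nu(2\pi y_0)\ne0$ and take $T=|n|/y_0$; the left side is $T^{-1/2}K_\nu(2\pi y_0)b_n$.
\end{proof}

\subsection{Horocycle maps}

\begin{proof}[Proof of Corollary~\ref{cor:maps}]
Let $F(r)=f\circ h_{Lr}(x)$. By the Euler--Maclaurin formula and the Fourier series of the sawtooth function, the difference to be estimated equals
\[
\frac{F(0)-F(N)}2-\sum_{j\ne0}\frac1{2\pi ij}\int_0^Ne^{2\pi ijr}F'(r)\,dr.
\]
The first term is bounded by \eqref{eq:crude}. For $|j|\le L$ we integrate by parts; the boundary terms of $j$ and $-j$ cancel, and $\int_0^Ne^{2\pi ijr}F(r)\,dr$ remains. For $|j|>L$ we use $F'(r)=L\,(Uf)\circ h_{Lr}(x)$. In both cases Theorem~\ref{thm:main} bounds the $j$-th term by a constant times
\[
\|f\|_5\,H(a_{\log NL}(x))^{1/2}\min(1,L/|j|)\,N(|j|N)^{-1/6-\delta}.
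\]
Summing over $j$ gives the statement.
\end{proof}

\section{Scaling of twisted averages}

For $K\ge1$ and $\chi\in C_c^\infty(0,1)$ let
\[
A_\chi f:=\int\chi(r)e^{iKr}f\circ h_{Kr}\,dr.
\]
Given also $Q\ge1$, define the \emph{rescaled norm}
\[
[F]_{K,Q}:=\max_{j,l\in\{0,1\}}K^{-j}Q^l\,\|V^lX^jF\|.
\]

\begin{lemma}\label{lem:scaling}
If $T=QK^2$ and $F=(A_\chi f)\circ a_{-\log T}$, then $[F]_{K,Q}\ll_\chi K^{-1/2}|f|_*$.
\end{lemma}

\begin{proof}
We first show, by spectral averaging, that
\begin{equation}\label{eq:L2}
\|A_\chi f\|\ll_\chi K^{-1/2}(\|f\|+\|Xf\|).
\end{equation}
Let $\sigma_f$ be the spectral measure of $f$ for the horocycle flow, and let $\hat\chi(\xi)=\int\chi(r)e^{i\xi r}dr$. By \eqref{eq:comm},
\[
\int_0^1\|A_\chi(f\circ a_y)\|^2dy=\int\!\!\int_0^1|\hat\chi(K(1+e^{-y}\xi))|^2\,dy\,d\sigma_f(\xi)\ll K^{-1}\|f\|^2.
\]
Here the inner integral is $O(1/K)$ by a change of variable if $|\xi|\ge1/2$, and by the decay of $\hat\chi$ if $|\xi|<1/2$. Since $f=\int_0^1\big(f-\frac{1-y}2Xf\big)\circ a_y\,dy$, inequality \eqref{eq:L2} follows.

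Next, $\operatorname{Ad}(\bu(-t))X=X+2tU$ and $\operatorname{Ad}(\bu(-t))V=V-tX-t^2U$. Together with an integration by parts, this gives
\begin{gather*}
XA_\chi=A_\chi X+2KA_{r\chi}U,\qquad VA_\chi=A_\chi V-KA_{r\chi}X-K^2A_{r^2\chi}U,\\
A_\chi U=-iA_\chi-K^{-1}A_{\chi'}.
\end{gather*}
So $V^lX^jA_\chi f$ is a bounded linear combination of terms $K^nA_{\tilde\chi}Df$, where $n\le j+2l$, $D\in\{1,X,V,X^2,VX\}$, and $\tilde\chi$ belongs to a finite set depending only on $\chi$. By \eqref{eq:L2} its norm is $O(K^{j+2l-1/2}|f|_*)$. Finally $\|V^lX^jF\|=T^{-l}\|V^lX^jA_\chi f\|$ and $Q/T=K^{-2}$.
\end{proof}

\section{A Sobolev trace theorem with phases}\label{sec:trace}

In this section we bound an integral over a unit horocycle arc by a sum over the stabilizer of its initial point. We write $\gamma t=(at+b)/(ct+d)$.

\begin{theorem}\label{thm:trace}
Let $K,Q\ge1$. There are four functions $\Omega(\rho,c)$, which vanish unless $\rho>0$, $|\log\rho|\le1/(2K)$ and $|c|\le2Q$, and satisfy
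\[
\Omega(\rho,c)\ll1,\qquad\Omega(\rho,c)-\Omega(\rho,c')\ll|c-c'|/Q,
\]
with the following property. Let $W$ be measurable and supported in $[0,1]$, with $|W|\le1$, and put
\[
\Sigma_\gamma:=\int W(\gamma t)\overline{W(t)}\,\Omega(ct+d,c)\,dt.
\]
Then, for all $z\in M$ and all smooth $F$,
\begin{equation}\label{eq:trace}
\Big|\int W(t)F(z\bu(t))\,dt\Big|^2\ll\frac KQ\,[F]_{K,Q}^2\,\max_\Omega\Big|\sum_{\gamma\in\Lambda_z}\Sigma_\gamma\Big|.
\end{equation}
Moreover $\Sigma_{\gamma^{-1}}=\overline{\Sigma_\gamma}$, and for $r\ge1$,
\begin{equation}\label{eq:trivial}
\sum_{\gamma\in\Lambda_z,\ |c|\le r}|\Sigma_\gamma|\ll H(z)(1+r/K).
\end{equation}
\end{theorem}

\begin{proof}
Let $\psi_0=1_{[0,1]}$ and $\psi_1(r)=(r-1)1_{[0,1]}(r)$, so that $u(0)=\int(\psi_0u+\psi_1u')$ for every smooth function $u$ on $\R$. We apply this identity along $X$ and then along $V$. For every $z'\in M$ we get
\begin{equation}\label{eq:repr}
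F(z')=\frac KQ\sum_{j,l\in\{0,1\}}\iint\psi_j(Ky)\psi_l(\zeta/Q)\,F_{jl}(z'\ba(y)\bv(\zeta))\,dy\,d\zeta,
\end{equation}
where $F_{jl}=(2K)^{-j}Q^lV^lX^jF$.

In the coordinates $g=\bu(t)\ba(y)\bv(\zeta)$ a Haar measure is $dg=e^{-y}dt\,dy\,d\zeta$. For fixed $j,l$ let
\[
\varphi(g)=W(t)\psi_j(Ky)\psi_l(\zeta/Q)e^y,
\]
and let $\varphi=0$ outside this chart. By \eqref{eq:repr}, the integral in \eqref{eq:trace} is the sum over $j,l$ of
\[
\frac KQ\int_G\varphi(g)F_{jl}(zg)\,dg=\frac KQ\int_{\Lambda_z\backslash G}\Big(\sum_{\gamma\in\Lambda_z}\varphi(\gamma g)\Big)F_{jl}(zg)\,dg.
\]
The square of the $L^2$ norm of the sum in parentheses is $\sum_\gamma\int_G\varphi(\gamma g)\overline{\varphi(g)}\,dg$.

Put $\rho=ct+d$. The point $\gamma g$ lies in the chart exactly when $\rho>0$, and then
\begin{equation}\label{eq:return}
\gamma\bu(t)=\bu(\gamma t)\begin{pmatrix}1/\rho&0\\c&\rho\end{pmatrix},\qquad
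\gamma g=\bu(\gamma t)\,\ba(y-2\log\rho)\,\bv(\zeta+e^yc/\rho).
\end{equation}
Hence $\int_G\varphi(\gamma g)\overline{\varphi(g)}\,dg=(Q/K)\Sigma_\gamma$, where, for $\rho>0$,
\[
\Omega(\rho,c)=\frac KQ\iint\psi_j(K(y-2\log\rho))\,\psi_j(Ky)\,\psi_l\Big(\frac{\zeta+e^yc/\rho}Q\Big)\psi_l\Big(\frac\zeta Q\Big)\frac{e^y}{\rho^2}\,dy\,d\zeta.
\]
The support and size of $\Omega$ can be read from this formula. The Lipschitz bound holds because $\psi_l$ has bounded variation. Now \eqref{eq:trace} is the Cauchy--Schwarz inequality, and $\Sigma_{\gamma^{-1}}=\overline{\Sigma_\gamma}$ follows from the invariance of $dg$.

If $\Sigma_\gamma\ne0$, the first identity in \eqref{eq:return} holds with $t,\gamma t\in[0,1]$ and $\rho\asymp1$, so $\|\gamma\|\ll1+|c|$. The condition on $\rho=ct+d$ gives $\Sigma_\gamma\ll\min(1,1/(K|c|))$. A dyadic summation using \eqref{eq:count} proves \eqref{eq:trivial}.
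\end{proof}

\begin{proof}[Proof of \eqref{eq:crude}]
Take $K=Q=1$, and choose $W$ so that $W(t)f(z'\bu(t))=|f(z'\bu(t))|$ on $[0,1]$. Theorem~\ref{thm:trace} gives
\[
\int_0^1|f(z'\bu(t))|\,dt\ll H(z')^{1/2}[f]_{1,1}.
\]
Also $|f(z')|\le\int_0^1(|f|+|Uf|)(z'\bu(t))\,dt$. Now take $z'=h_t(x)$ and use \eqref{eq:height} with $T'=1$.
\end{proof}

\section{A bilinear estimate}

This section is independent of the lattice, and its implied constants are absolute. Let $N\ge1$ be an integer and $J=[1/8,3]$. Consider finite families, with repetitions allowed,
\[
\cX\ \text{ of points }x=(t,p)\in[0,1]\times[1,2],\qquad\cY\ \text{ of points }y=(s,q)\in[2,3]\times J.
\]
We count ordered pairs, including the diagonal ones:
\begin{align*}
\cE(\cX)&:=\#\{(x,x'):|t-t'|\le N^{-1}\},\\
\cE(\cY)&:=\#\{(y,y'):|s-s'|\le N^{-3/4},\ |q-q'|\le3N^{-1/4}\}.
\end{align*}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:size}
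|\cX|\le(N\cE(\cX))^{1/2},\qquad|\cY|\ll(N\cE(\cY))^{1/2}.
\end{equation}
For $\kappa\in[-3,3]$ let
\[
\phi(x,y):=\frac{p^2-\kappa pq+q^2}{s-t}.
\]

\begin{theorem}\label{thm:bilinear}
Let $N^{1.9}\le R\le N^{2.001}$. For each $x\in\cX$ let $W_x$ be a $1$-Lipschitz function on $[2,3]\times J$ with $|W_x|\le1$. Then
\[
\sum_{y\in\cY}\Big|\sum_{x\in\cX}W_x(y)e^{iR\phi(x,y)}\Big|\ll N^{1-\eta}\,\cE(\cX)^{1/2}\cE(\cY)^{1/2}.
\]
\end{theorem}

By \eqref{eq:size} we may assume that $N$ is large. We fix the parameters
\begin{gather*}
k=12,\qquad m=300,\qquad L=\lceil N^{1/600}\rceil,\qquad P=\lceil N^{1/4}\rceil,\\
r_1=N^{1/6},\qquad\tau=N^{-13\eta},\qquad\varepsilon=N^{-24\eta}.
\end{gather*}
For $0\le j\le m$ divide $[2,3]$ into $L^j$ equal intervals, called intervals of \emph{generation} $j$. Note that $N^{1/2}\le L^m\ll N^{1/2}$. For each interval $I$ of generation $m$, divide $I\times J$ into $P\times P$ equal rectangles, called \emph{cells}. There are $\asymp N$ cells, and their sides are at most $N^{-3/4}$ and $3N^{-1/4}$.

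\subsection{Reduction to a moment}
Let $Z=(N\cE(\cX))^{1/2}$, and divide $[0,1]$ into $N$ equal intervals. Call such an interval \emph{heavy} if it contains the coordinate $t$ of more than $N^{\eta-1}Z$ points of $\cX$. The heavy intervals contain at most $\cE(\cX)/(N^{\eta-1}Z)=N^{-\eta}Z$ points in all. By \eqref{eq:size} these points make an acceptable contribution.

Let $\nu$ be the counting measure of the remaining points, divided by $Z$. It has mass at most $1$, and
\begin{equation}\label{eq:frostman}
\nu\{x:|t-t_0|\le r\}\ll N^\eta r\qquad(t_0\in\R,\ r\ge1/N).
\end{equation}
Put $S(y)=\int W_x(y)e^{iR\phi(x,y)}d\nu(x)$, and for each closed cell $\square$ let $y_\square$ be a point of $\square$ at which $|S|$ is largest. We will prove that
\begin{equation}\label{eq:moment}
\operatorname{avg}_\square|S(y_\square)|^k\ll N^{-k\eta}.
\end{equation}
This implies the theorem. Indeed, by the Cauchy--Schwarz and H\"older inequalities,
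\[
Z\sum_{y\in\cY}|S(y)|\le Z\,\cE(\cY)^{1/2}\Big(\sum_\square|S(y_\square)|^2\Big)^{1/2}\ll Z\,\cE(\cY)^{1/2}N^{1/2-\eta}.
\]

For a tuple $\omega=(x_1,\dots,x_k)$ let
\[
\Psi_\omega(y)=R\sum_{n=1}^k\phi(x_n,y),\qquad W_\omega=\prod_{n=1}^kW_{x_n},
\]
so that $S^k=\int W_\omega e^{i\Psi_\omega}d\nu^k(\omega)$. Call $\omega$ \emph{separated} if $|t_n-t_{n'}|\ge\tau$ for $n\ne n'$. By \eqref{eq:frostman} the other tuples have measure $O(N^\eta\tau)=O(N^{-k\eta})$, and we discard them. From now on all tuples are separated, and $\mu$ is the restriction of $\nu^k$ to them. For a set $E$ of tuples put
\[
S_E=\int_EW_\omega e^{i\Psi_\omega}d\mu(\omega).
\]

\subsection{Distances between phases}
For an interval $I\subset[2,3]$ define the pseudo-metric
\[
d_I(\omega,\omega'):=\sup_{I\times J}\max\big(|I|\,|\partial_s\Psi|,\ |\partial_q\Psi|\big),\qquad\text{where }\Psi=\Psi_\omega-\Psi_{\omega'},
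\]
and let $\mu_I(\omega,r):=\mu\{\omega':d_I(\omega,\omega')\le r\}$.

We use the Remez inequality in the form given by Brudnyi and Ganzburg \cite{BG}. If $\mathcal P$ is a real polynomial of degree at most $n$, and $E$ is a subset of positive measure of a convex body $B\subset\R^d$, then
\begin{equation}\label{eq:remez}
\sup_B|\mathcal P|\le(4d\,|B|/|E|)^n\sup_E|\mathcal P|.
\end{equation}

\begin{lemma}\label{lem:dist}
The following hold.
\begin{enumerate}
\item[(a)] There is an absolute constant $C_0\ge1$ such that $d_I\le C_0L^{47}d_{I'}$ whenever $I'\subset I$ and $|I|=L|I'|$.
\item[(b)] The mean value of $W_\omega\overline{W_{\omega'}}\,e^{i(\Psi_\omega-\Psi_{\omega'})}$ over $I\times J$ is $O(d_I(\omega,\omega')^{-1/49})$.
\item[(c)] For $I=[2,3]$ and every $\omega$, we have $\mu_I(\omega,r_1)\ll N^{-k(1-\eta)}$.
\item[(d)] For $I$ of generation $m$, the tuples can be divided into $O(N^{11.18})$ classes of $d_I$-diameter at most $r_1$.
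\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Psi=\Psi_\omega-\Psi_{\omega'}$ and $\Pi(s)=\prod_{n=1}^k(s-t_n)(s-t'_n)$. On $[2,3]$ we have $\Pi\asymp1$. The function $\Pi^2\partial_s\Psi$ is a polynomial of degree at most $46$ in $s$ and $2$ in $q$. The function $\Pi\,\partial_q\Psi$ is a polynomial of degree at most $23$ in $s$ and $1$ in $q$.

(a) Apply \eqref{eq:remez} in the variable $s$, for each $q$. One further factor $L$ comes from the factor $|I|$ in the definition of $d_I$.

(b) We may assume that $\Delta:=d_I(\omega,\omega')\ge1$. Rescale $I$ to unit length, and let $\partial$ be a partial derivative with $\sup|\partial\Psi|=\Delta$. By \eqref{eq:remez} with $n=48$, the set where $|\partial\Psi|\le\Delta^{1/49}$ has area
\[
\ll(\Delta^{1/49}/\Delta)^{1/48}=\Delta^{-1/49}.
\]
On each line in the direction of $\partial$, the function $\partial\Psi$ is rational of bounded degree. So the rest of the line consists of $O(1)$ intervals on which $\partial\Psi$ is monotone and $|\partial\Psi|>\Delta^{1/49}$. The amplitude is bounded and has bounded Lipschitz constant. An integration by parts shows that each interval contributes $O(\Delta^{-1/49})$.

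(c) Suppose that $d_I(\omega,\omega')\le r_1$. The function $\partial_q\Psi$ is affine in $q$, with slope $2R\,D(s)$, where
\[
D(s)=\sum_{n=1}^k\Big(\frac1{s-t_n}-\frac1{s-t'_n}\Big).
\]
So the polynomial $\Pi D$, of degree at most $23$, is $O(r_1/R)$ on $[2,3]$, and therefore also on $[0,1]$. Evaluating it at $s=t_j$ gives
\[
\prod_{n\ne j}|t_j-t_n|\,\prod_{n=1}^k|t_j-t'_n|\ll r_1/R.
\]
Both tuples are separated, so all factors but at most one are at least $\tau/2$. Hence
\[
\min_n|t_j-t'_n|\ll r_1R^{-1}\tau^{-22}\le N^{-1.7}
\]
for every $j$. As $\tau>2/N$, after a permutation of $\omega'$ we have $|t_j-t'_j|\le1/N$ for all $j$. The claim follows from \eqref{eq:frostman}.

(d) Write $\Psi_\omega=A_0(s)+A_1(s)q+A_2(s)q^2$. The derivatives of $A_0,A_1,A_2$ of order at most $4$ are $O(R)$. Replace these three functions by their Taylor polynomials of degree $3$ at an endpoint $s_0$ of $I$. This changes $d_I$ by $O(R|I|^4)=O(N^{0.001})$. The term $A_0(s_0)$ does not affect $d_I$. It therefore suffices to prescribe, to within a small constant times $r_1$, the eleven numbers
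\[
|I|^jA_0^{(j)}(s_0)\quad(1\le j\le3),\qquad|I|^jA_1^{(j)}(s_0),\quad|I|^jA_2^{(j)}(s_0)\quad(0\le j\le3).
\]
A number of order $j$ is $O(N^{2.001-j/2})$, so it requires $O(N^{2.001-j/2-1/6})$ choices. The exponents add up to $11(2.001-1/6)-9<11.18$.
\end{proof}

\subsection{The choice of scale}
Let $r_2:=C_0L^{47}r_1$, so that $r_2\ll N^{0.245}$. We say that $\omega$ \emph{branches} at an interval $I$ of generation less than $m$ if
\[
\mu_I(\omega,r_1)\le\varepsilon\,\mu_I(\omega,r_2).
\]

\begin{lemma}\label{lem:branch}
If every tuple of $E$ branches at $I$, then $\operatorname{avg}_{\square\subset I\times J}|S_E(y_\square)|\ll N^{-k\eta}$.
\end{lemma}

\begin{proof}
Choose $\omega_1\in E$ which maximizes $\mu_I(\cdot,r_2)$, and let $E_1$ be the set of $\omega\in E$ with $d_I(\omega,\omega_1)\le2r_2$. Repeat with $E\setminus E_1$, and so on. This gives a finite partition of $E$ into sets $E_l$ with centers $\omega_l$. Put $\beta_l=\mu_I(\omega_l,r_2)$. The balls of radius $r_2$ about the centers are disjoint, so $\sum_l\beta_l\le1$. For $\omega\in E_l$, branching and the choice of $\omega_l$ give $\mu_I(\omega,r_1)\le\varepsilon\beta_l$.

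Expand the square $|S_{E_l}|^2$. We treat the pairs at distance at most $r_1$ trivially, and the other pairs by Lemma~\ref{lem:dist}(b). The mean value of $|S_{E_l}|^2$ over $I\times J$ is then
\[
\ll\varepsilon\beta_l\,\mu(E_l)+r_1^{-1/49}\mu(E_l)^2.
\]
The sides of a cell are at most $|I|/P$ and $3/P$, and $E_l$ lies within distance $2r_2$ of $\omega_l$. So $e^{-i\Psi_{\omega_l}}S_{E_l}$ varies by $O(\mu(E_l)r_2/P)$ on each cell. All cells have the same area, and therefore
\[
\operatorname{avg}_{\square\subset I\times J}|S_{E_l}(y_\square)|\ll(\varepsilon\beta_l\,\mu(E_l))^{1/2}+\mu(E_l)\big(r_1^{-1/98}+r_2/P\big).
\]
By the Cauchy--Schwarz inequality, the sum over $l$ is
\[
\ll\varepsilon^{1/2}+r_1^{-1/98}+r_2/P\ll N^{-k\eta}+N^{-1/588}+N^{-0.005}.
\]
Since $k\eta=0.0012<1/588$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bilinear}]
It remains to prove \eqref{eq:moment}. For an interval $I$ of generation less than $m$, let $E(I)$ be the set of tuples which branch at $I$, but at no interval of an earlier generation containing $I$. This set depends only on $I$.

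Let $I_0\supset I_1\supset\dots\supset I_m$ be intervals of successive generations, and let $E^*$ be the set of tuples which branch at none of $I_0,\dots,I_{m-1}$. For $\omega\in E^*$ and $j<m$, Lemma~\ref{lem:dist}(a) gives
\[
\mu_{I_{j+1}}(\omega,r_1)\le\mu_{I_j}(\omega,r_2)\le\varepsilon^{-1}\mu_{I_j}(\omega,r_1).
\]
By iteration and Lemma~\ref{lem:dist}(c), $\mu_{I_m}(\omega,r_1)\ll\varepsilon^{-m}N^{-k(1-\eta)}$. The same bound then holds for the measure of each class in Lemma~\ref{lem:dist}(d) which meets $E^*$. Hence
\[
\mu(E^*)\ll N^{11.18}\cdot N^{0.72}\cdot N^{-11.9988}\le N^{-k\eta}.
\]
The sets $E(I_0),\dots,E(I_{m-1}),E^*$ partition the separated tuples. So, for every cell $\square\subset I_m\times J$,
\[
|S(y_\square)|^k\le\sum_{j<m}|S_{E(I_j)}(y_\square)|+O(N^{-k\eta}).
\]
We average over all cells and apply Lemma~\ref{lem:branch} to each interval of each of the $m=300$ generations. This gives \eqref{eq:moment}.
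\end{proof}

\section{Twisted horocycle flows: effective equidistribution}\label{sec:equi}

\subsection{Factorization of close returns}
Fix $z\in M$ and write $\Lambda=\Lambda_z$. The elements of $G$ with positive lower left entry are parametrized by
\[
\bg(\alpha,t,p):=\bu(\alpha)\begin{pmatrix}0&-p/\sqrt N\\\sqrt N/p&0\end{pmatrix}\bu(t),\qquad\alpha,t\in\R,\ p>0.
\]
In these coordinates $dg$ is an absolute constant times $Np^{-3}d\alpha\,dt\,dp$. If $g_1=\bg(\alpha_1,t,p)$ and $g_2=\bg(\alpha_2,s,q)$, then
\begin{equation}\label{eq:product}
g_1g_2^{-1}=\bu(\alpha_1)\begin{pmatrix}p/q&0\\N(s-t)/(pq)&q/p\end{pmatrix}\bu(-\alpha_2).
\end{equation}
For $s\ne t$ the entries of this product satisfy
\begin{equation}\label{eq:entries}
c=\frac{N(s-t)}{pq},\qquad\frac ac=\alpha_1+\frac{p^2}{N(s-t)},\qquad\frac dc=-\alpha_2+\frac{q^2}{N(s-t)},
\end{equation}
and therefore
\begin{equation}\label{eq:phase}
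\frac{a+d-\kappa}c=\alpha_1-\alpha_2+\frac1N\,\phi\big((t,p),(s,q)\big).
\end{equation}
We will use the unfolding identity
\begin{equation}\label{eq:unfold}
\int_{\Lambda\backslash G}\sum_{g_1,g_2\in\Lambda g}\Xi(g_1,g_2)\,dg=\sum_{\gamma\in\Lambda}\int_G\Xi(\gamma g_2,g_2)\,dg_2=\sum_{\gamma\in\Lambda}\int_G\Xi(g_1,\gamma^{-1}g_1)\,dg_1,
\end{equation}
valid for bounded measurable $\Xi$ of compact support.

For $g\in G$ define
\begin{align*}
\cX_g&=\Lambda g\cap\{\bg(\alpha_1,t,p):|\alpha_1|\le2,\ (t,p)\in[0,1]\times[1,2]\},\\
\cY_g&=\Lambda g\cap\{\bg(\alpha_2,s,q):|\alpha_2|\le2,\ (s,q)\in[2,3]\times J\}.
\end{align*}
We regard these sets as families of points $(t,p)$ and $(s,q)$.

\begin{lemma}\label{lem:energy}
We have $\int_{\Lambda\backslash G}\big(\cE(\cX_g)+\cE(\cY_g)\big)\,dg\ll H(z)N$.
\end{lemma}

\begin{proof}
Let $\mathcal B=\bg([-2,2]\times[0,3]\times J)$. It suffices to count the pairs $g_1,g_2\in\Lambda g\cap\mathcal B$ whose coordinates satisfy $|s-t|\le\epsilon_1$ and $|p-q|\le\epsilon_2$, for
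\[
(\epsilon_1,\epsilon_2)=(N^{-1},3)\quad\text{and}\quad(\epsilon_1,\epsilon_2)=(N^{-3/4},3N^{-1/4}).
\]
By \eqref{eq:product}, the element $\gamma=g_1g_2^{-1}$ then satisfies
\[
|c|\ll N\epsilon_1,\qquad\|\gamma\|\ll1+|c|,\qquad|d+\alpha_2c-1|=|q/p-1|\ll\epsilon_2.
\]
For fixed $\gamma$ the last condition confines $\alpha_2$ to an interval of length $O(\epsilon_2/|c|)$. So the admissible $g_2$ have measure $O(N\min(1,\epsilon_2/|c|))$. By \eqref{eq:unfold} and a dyadic summation using \eqref{eq:count}, the integral of the number of pairs is
\[
\ll H(z)N(1+N\epsilon_1\epsilon_2)\ll H(z)N.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kloos}]
Denote the summand by $\Theta(\gamma)$. It vanishes unless $\|\gamma\|\ll N$, so by \eqref{eq:count} we may assume $N\ge9$.

Fix $\gamma$ with $\Theta(\gamma)\ne0$. For each $(t,p,s)\in[0,1]\times[1,2]\times[2,3]$, equations \eqref{eq:entries} determine unique values of $q,\alpha_1,\alpha_2$ with $\gamma=g_1g_2^{-1}$. These values satisfy $q\in J$ and $|\alpha_1|,|\alpha_2|\le2$. In the variables $(t,p,s)$ the measure $dg_1$ is an absolute constant times
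\[
p^{-1}(s-t)^{-2}\,dt\,dp\,ds.
\]
The total measure of these factorizations is thus an absolute constant $c_0>0$. By \eqref{eq:unfold},
\[
c_0\sum_{\gamma\in\Lambda}\Theta(\gamma)=\int_{\Lambda\backslash G}\ \sum_{g_2\in\cY_g}\ \sum_{g_1\in\cX_g}\Theta(g_1g_2^{-1})\,dg.
\]
By \eqref{eq:entries} and \eqref{eq:phase}, with $R=T/N$,
\[
\Theta(g_1g_2^{-1})=w_2(-\alpha_2)e^{-iT\alpha_2}\cdot w_1(\alpha_1)e^{iT\alpha_1}w_3\Big(\frac{s-t}{pq}\Big)\cdot e^{iR\phi((t,p),(s,q))}+O(1/N).
\]
The first factor is bounded and depends only on $g_2$. For fixed $g_1$, the second factor is a bounded function of $(s,q)\in[2,3]\times J$ with bounded Lipschitz constant. Theorem~\ref{thm:bilinear}, together with \eqref{eq:size} for the error term, bounds the double sum by $O(N^{1-\eta}\cE(\cX_g)^{1/2}\cE(\cY_g)^{1/2})$. We integrate over $g$ and apply Lemma~\ref{lem:energy}.
\end{proof}

\subsection{The rescaling argument}

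\begin{proof}[Proof of Theorem~\ref{thm:tent}]
By \eqref{eq:crude} we may assume that $T$ is large. Let
\[
Q=T^{1/(3-2\eta)},\qquad K=Q^{1-\eta},\qquad z=a_{\log T}(x),
\]
so that $T=QK^2$. Fix $\chi\in C_c^\infty(0,1)$ with $\int\chi=1$. Let $\mathcal I$ be the integral to be estimated. Since $w$ is Lipschitz,
\[
\int w(t/T)e^{it}(A_\chi f)\circ h_t(x)\,dt=\mathcal I+O\Big(\frac KT\int_0^{2T}|f\circ h_t(x)|\,dt\Big).
\]
By \eqref{eq:crude} the error is $O(KT^{1/2}H(z)^{1/2}|f|_*)$, and $KT^{1/2}=TQ^{-1/2}$. The left side equals $T\int W(t)F(z\bu(t))\,dt$, where
\[
W(t)=w(t)e^{iTt},\qquad F=(A_\chi f)\circ a_{-\log T}.
\]
Theorem~\ref{thm:trace} and Lemma~\ref{lem:scaling} now give
\begin{equation}\label{eq:almost}
\mathcal I\ll TQ^{-1/2}|f|_*\Big(H(z)+\max_\Omega\Big|\sum_{\gamma\in\Lambda_z}\Sigma_\gamma\Big|\Big)^{1/2}.
\end{equation}

We claim that $\sum_\gamma\Sigma_\gamma\ll H(z)$. The terms with $c=0$ are covered by \eqref{eq:trivial}. The terms with $c<0$ are the conjugates of those with $c>0$. For $c>0$ we insert the partition of unity
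\[
1=\sum_{N\in2^{\Z}}\vartheta(c/N),\qquad\vartheta(\xi)=w(\tfrac12\log_2\xi),
\]
where $\vartheta$ is supported in $[1,4]$. The values $N<K$ contribute $O(H(z))$ in all, by \eqref{eq:trivial} with $r=4K$. The values $N>2Q$ contribute nothing.

Let $K\le N\le2Q$. Then $N^{2.9}\le T\le N^{3.001}$, because $T$ is large and $(3-2\eta)/(1-\eta)<3.001$. In $\Sigma_\gamma$ we use the variable $\rho=ct+d$, for which
\[
t=\frac\rho c-\frac dc,\qquad\gamma t=\frac ac-\frac1{c\rho},\qquad\gamma t-t=\frac{a+d-\kappa}c,\qquad\kappa:=\rho+\frac1\rho\in[2,3].
\]
With $w_3(\xi)=\vartheta(\xi)\Omega(\rho,N\xi)/\xi$, the contribution of $N$ is
\[
\frac1N\int_{|\log\rho|\le1/(2K)}\ \sum_{\gamma}w\Big(\frac ac-\frac1{c\rho}\Big)w\Big(\frac\rho c-\frac dc\Big)w_3\Big(\frac cN\Big)e^{iT(a+d-\kappa)/c}\,d\rho.
\]
The Lipschitz constant of $w_3$ is $O(1+N/Q)=O(1)$. We replace the first two factors by $w(a/c)w(-d/c)$. This affects only terms with $\|\gamma\|\ll N$, each by $O(1/N)$, so it changes the sum by $O(H(z)N)$. By Theorem~\ref{thm:kloos}, the contribution of $N$ is therefore $O(H(z)N^{1-\eta}/K)$. The sum over the powers of two $N\le2Q$ is $O(H(z)Q^{1-\eta}/K)=O(H(z))$, which proves the claim.

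Finally, in \eqref{eq:almost} we have $TQ^{-1/2}=T^{1-1/(6-4\eta)}$, and
\[
\frac1{6-4\eta}>\frac16+\frac\eta9>\frac16+\delta.\qedhere
\]
\end{proof}

\section{A result on Shah's question}

In this section $M$ is compact. Rather than approximate $n^{1+\theta}$ by arithmetic progressions, as in \cite{V} and \cite{FFT}, we apply Poisson summation directly and use the following bound.

\begin{proposition}\label{prop:curved}
Let $w_0\in C_c^\infty(0,1)$, and let $\Phi\in C^\infty[0,1]$ with $\Phi'>0$. For all $x\in M$ and $T\ge1$,
\[
\int_0^1w_0(t)e^{iT\Phi(t)}f\circ h_{Tt}(x)\,dt\ll_{w_0,\Phi}T^{-1/6}\big(\|f\|_\infty+|f|_*+|Xf|_*\big).
\]
\end{proposition}

\begin{proof}
We may assume that $T$ is large. Let $K=Q=T^{1/3}$, $z=a_{\log T}(x)$, $\ell=-\log\Phi'$ and $f_y=f\circ a_{-y}$. Fix $\chi\in C_c^\infty(0,1)$ with $\int\chi=1$.

For $r\in[0,1]$ make the substitution $t\mapsto t+Kr/(T\Phi'(t))$. It changes $w_0(t)\,dt$ by $O(K/T)\,dt$, and it changes $T\Phi(t)$ by $Kr+O(K^2/T)$. Average over $r$ with weight $\chi$, and use $\bu(Kr/\Phi')=\ba(\ell)\bu(Kr)\ba(-\ell)$. The integral becomes
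\[
\int_0^1w_0(t)e^{iT\Phi(t)}(A_\chi f_{\ell(t)})\big(x\bu(Tt)\ba(\ell(t))\big)\,dt+O(T^{-1/3}\|f\|_\infty).
\]
With $\ell_0=\min\ell$ we have $f_{\ell(t)}=f_{\ell_0}-\frac12\int_{\ell_0}^{\ell(t)}(Xf)_y\,dy$. We apply Lemma~\ref{lem:scaling} to $f_{\ell_0}$ and to each $(Xf)_y$. It is then enough to prove that, for $|W|\le1$ supported in $[0,1]$,
\begin{equation}\label{eq:curve}
\int W(t)F\big(z\bu(t)\ba(\ell(t))\big)\,dt\ll[F]_{K,Q}.
\end{equation}

Use \eqref{eq:repr} at $z'=z\bu(t)\ba(\ell(t))$ and follow the proof of Theorem~\ref{thm:trace}, now with
\[
\varphi(g)=W(t)\,\psi_j(K(y-\ell(t)))\,\psi_l(\zeta/Q)\,e^y.
\]
Since $K=Q$, inequality \eqref{eq:curve} follows once we show that $\sum_\gamma\int_G|\varphi(\gamma g)\varphi(g)|\,dg\ll1$. By \eqref{eq:return}, the term of $\gamma$ is at most a constant times the measure of the set of $t\in[0,1]$ with
\[
\gamma t\in[0,1],\qquad\rho=ct+d>0,\qquad|2\log\rho+\ell(\gamma t)-\ell(t)|\le1/K.
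\]
These conditions force $\rho\asymp1$, and the term vanishes unless $|c|\ll Q$ and $\|\gamma\|\ll1+|c|$. The points $t\in[0,1]$ with $\gamma t\in[0,1]$ and $\rho$ in a fixed compact subinterval of $(0,\infty)$ form an interval. On it the function $2\log\rho+\ell(\gamma t)-\ell(t)$ has derivative $2c/\rho+O(1)$. So the measure is $O(1/(K|c|))$ when $|c|$ exceeds a suitable constant. By \eqref{eq:count} the sum over $\gamma$ is $O(1+Q/K)=O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shah}]
By approximation and dyadic summation, it suffices to show that
\[
\frac1N\sum_n\omega(n/N)f\circ h_{n^{1+\theta}}(x)\to0\qquad(N\to\infty)
\]
for $\omega\in C_c^\infty(1,2)$ and smooth $f$ of mean zero. By Poisson summation this expression equals $\sum_{j\in\Z}\mathcal I_j$, where
\[
\mathcal I_j=\int\omega(r)e^{2\pi ijNr}f\circ h_{(Nr)^{1+\theta}}(x)\,dr.
\]
Substitute $r=\Phi(t):=(1+(2^{1+\theta}-1)t)^{1/(1+\theta)}$. Then $(Nr)^{1+\theta}=N^{1+\theta}+T_0t$ with $T_0\asymp N^{1+\theta}$. In particular $\mathcal I_0\to0$, by the unique ergodicity of the horocycle flow \cite{Fu}.

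For $j\ne0$ we rescale by \eqref{eq:rescale} with $\lambda=2\pi|j|N/T_0$, and apply Proposition~\ref{prop:curved}, or its complex conjugate, with $T=2\pi|j|N$. This gives
\[
\mathcal I_j\ll_{f,\omega}(|j|N)^{-1/6}(1+|j|N^{-\theta}).
\]
The terms with $1\le|j|\le N^{\theta+\epsilon}$ thus contribute $O(N^{(5\theta-1)/6+2\epsilon})$. This tends to zero for small $\epsilon>0$, since $\theta<1/5$. For the other terms, integrating by parts $l$ times gives $\mathcal I_j\ll_{l,f,\omega}(N^\theta/|j|)^l$. Their sum tends to zero if $l$ is large enough.
\end{proof}

\begin{thebibliography}{FFT}

\bibitem[An]{An} K.~Andritsch, \emph{Density of almost squares of horospherical orbits in non-uniform quotients of $\SL_2(\R)\times\SL_2(\R)$}, arXiv:2609.24752.

\bibitem[BR]{BR} J.~Bernstein \& A.~Reznikov, \emph{Analytic continuation of representations and estimates of automorphic forms}, Ann. of Math. \textbf{150}, 1999, 329--352.

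\bibitem[BD]{BD} J.~Bourgain \& S.~Dyatlov, \emph{Fourier dimension and spectral gaps for hyperbolic surfaces}, Geom. Funct. Anal. \textbf{27}, 2017, 744--771.

\bibitem[BK]{BK} J.~Bourgain \& A.~Kontorovich, \emph{On Zaremba's conjecture}, Ann. of Math. \textbf{180}, 2014, 137--196.

\bibitem[BG]{BG} Yu.~A.~Brudnyi \& M.~I.~Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Math. USSR Izv. \textbf{7}, 1973, 345--356.

\bibitem[FFT]{FFT} L.~Flaminio, G.~Forni \& J.~Tanis, \emph{Effective equidistribution of twisted horocycle flows and horocycle maps}, Geom. Funct. Anal. \textbf{26}, 2016, 1359--1448. Theorem numbers refer to arXiv:1507.05147, July 2015.

\bibitem[Fu]{Fu} H.~Furstenberg, \emph{The unique ergodicity of the horocycle flow}, Lecture Notes in Math. \textbf{318}, Springer, 1973, 95--115.

\bibitem[Go]{Go} A.~Good, \emph{Cusp forms and eigenfunctions of the Laplacian}, Math. Ann. \textbf{255}, 1981, 523--548.

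\bibitem[IK]{IK} H.~Iwaniec \& E.~Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. \textbf{53}, 2004.

\bibitem[RS]{RS} A.~Reznikov \& F.~Su, \emph{Lattice points counting and bounds on periods of Maass forms}, arXiv:1610.08913.

\bibitem[TV]{TV} J.~Tanis \& P.~Vishe, \emph{Uniform bounds for period integrals and sparse equidistribution}, arXiv:1501.05228.

\bibitem[V]{V} A.~Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. \textbf{172}, 2010, 989--1094.

\end{thebibliography}
\end{document}
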